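\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CAT}{\mathrm{CAT}(0)}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title[The trace class and $\CAT$ spaces]{The trace class, $\CAT$ spaces, and\\ the metric Kwapie\'n--Sch\"utt inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Naor and Schechtman (2016) introduced a metric version of an inequality of Kwapie\'n and Sch\"utt, and proved it for $L_1$. Their argument passes through Hilbert space, and the case of the trace class $S_1$ was left open. We prove the inequality for $S_1$, and for the predual of every von Neumann algebra. To do so, we show that such a space, equipped with the square root of its metric, is isometric to a subset of a $\CAT$ space, and that every $\CAT$ space satisfies the quadratic form of the inequality. It follows that the Schatten classes $S_p$ with $1\leq p<2$ embed coarsely into $\CAT$ spaces, although they do not embed coarsely into Hilbert space, and that $\ell_q(\ell_p)$ embeds coarsely into a $\CAT$ space exactly when $q\leq p\leq2$.
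\end{abstract}

\maketitle

\section{Introduction}\label{intro-sec}

By a classical theorem of Schoenberg \cite{Sch}, the space $L_1$ with the metric $\|x-y\|_1^{1/2}$ is isometric to a subset of a Hilbert space. Hence a linear inequality among distances holds in $L_1$ as soon as the same inequality among squared distances holds on the real line, where Fourier analysis is available. Naor and Schechtman \cite{NS} used this principle to prove a metric version of a linear inequality of Kwapie\'n and Sch\"utt \cite{KS1,KS2}.

To state it, write $[n]=\{1,\ldots,n\}$, and let $\F_2^{n\times m}$ be the additive group of $n\times m$ matrices over the field with two elements. Denote its standard basis by $(e_{jk})$. For $j\in[n]$ and $\kappa=(\kappa_1,\ldots,\kappa_n)\in[m]^n$, put
\[
r_j=\sum_{k=1}^m e_{jk},\qquad t_\kappa=\sum_{j=1}^n e_{j\kappa_j}.
\]
Adding $r_j$ changes every entry of one row, and adding $t_\kappa$ changes one entry of every row. Expectations over $x\in\F_2^{n\times m}$ and $\kappa\in[m]^n$ always refer to independent uniformly distributed variables.

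\begin{definition}[Naor and Schechtman \cite{NS}]\label{KS-def}
A metric space $(X,d_X)$ is a \emph{KS space with constant $C$} if, for every even positive integer $n$, every map $f:\F_2^{n\times n}\to X$ satisfies
\begin{equation}\label{KS-ineq}
\frac1n\sum_{j=1}^n\E\, d_X\big(f(x+r_j),f(x)\big)
\leq C\,\E\, d_X\big(f(x+t_\kappa),f(x)\big).
\end{equation}
\end{definition}

It was proved in \cite{NS} that $L_1$ is a KS space, with best constant $2e^2/(e^2-1)$. This showed that the $n$-fold Pythagorean power of the $n$-dimensional Hamming cube needs distortion of order $\sqrt n$ in $L_1$. It also gave a new obstruction to coarse and uniform embeddings.

The Schatten classes $S_p$, and in particular the trace class $S_1$, lie outside the range of this method. For $1\leq p<2$, the space $S_p$ has no coarse or uniform embedding into a Hilbert space (see Proposition \ref{not-Hilbert-prop}), so no power of its metric is Hilbertian, even up to a constant factor. The linear inequality is known for $S_1$ \cite{KS2}, but whether $S_1$ is a KS space was left open in \cite{NS}. We settle this problem.

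\begin{theorem}\label{main-th}
The trace class $S_1$ is a KS space with constant $6+4\sqrt2$. The same is true of the predual of every von Neumann algebra.
\end{theorem}

The proof keeps the first step of the commutative argument, with a nonpositively curved space in place of the Hilbert space. Fourier analysis then has to be replaced by a geometric argument. Both parts give new information on $\CAT$ spaces, which we describe next.

\subsection{A noncommutative version of Schoenberg's embedding}
For a von Neumann algebra $\M$, let $L_p(\M)$ be the associated noncommutative $L_p$-space (see \cite{PX}). The space $L_1(\M)$ is the predual of $\M$, and $L_p(B(\ell_2))=S_p$.

\begin{theorem}\label{embedding-th}
Let $1\leq p\leq2$, and let $\M$ be a von Neumann algebra. There exist a complete $\CAT$ space $(X,d_X)$ and a map $F:L_p(\M)\to X$ such that
\[
d_X\big(F(x),F(y)\big)^2=\|x-y\|_p^p
\]
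for all $x,y\in L_p(\M)$.
\end{theorem}

Thus every linear inequality among squared distances that is valid in all $\CAT$ spaces remains valid in $L_p(\M)$ when $d_X(x,y)^2$ is replaced by $\|x-y\|_p^p$. These are the quadratic metric inequalities studied by Andoni, Naor and Neiman \cite{ANN}.

A Banach space embeds uniformly, or coarsely, into a Hilbert space if and only if it is linearly isomorphic to a subspace of $L_0(\mu)$ for some probability measure $\mu$. The uniform case is due to Aharoni, Maurey and Mityagin \cite{AMM}, and the coarse case to Randrianarivony \cite{Ra}. Theorem \ref{embedding-th} shows that neither characterization extends to $\CAT$ targets.

\begin{corollary}\label{Schatten-cor}
For $1\leq p<\infty$, the following conditions are equivalent.
\begin{enumerate}
\item[$(\mathrm a)$] $S_p$ embeds coarsely into a $\CAT$ space.
\item[$(\mathrm b)$] $S_p$ embeds uniformly into a $\CAT$ space.
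\item[$(\mathrm c)$] $S_p$ is a KS space.
\item[$(\mathrm d)$] $p\leq2$.
\end{enumerate}
In particular, there are Banach spaces that embed coarsely and uniformly into a $\CAT$ space, but neither coarsely nor uniformly into a Hilbert space.
\end{corollary}

\subsection{The quadratic Kwapie\'n--Sch\"utt inequality}
Eskenazis, Mendel and Naor \cite{EMN} answered a question of Gromov by proving that $\ell_p$ has no coarse embedding into a $\CAT$ space when $p>2$. Their obstruction is sharp metric cotype $2$. They also reviewed the earlier obstructions to coarse embeddings, including the inequality of \cite{NS}, and explained why these did not yield their theorem. We show that this inequality does hold under nonpositive curvature.

\begin{theorem}\label{quadratic-th}
Let $(X,d_X)$ be a $\CAT$ space, and let $n$ and $m$ be positive integers with $m$ even. Every map $f:\F_2^{n\times m}\to X$ satisfies
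\begin{equation}\label{quadratic-ineq}
\sum_{j=1}^n\E\, d_X\big(f(x+r_j),f(x)\big)^2
\leq\big(2\sqrt n+\sqrt{2m}\big)^2\,\E\, d_X\big(f(x+t_\kappa),f(x)\big)^2.
\end{equation}
\end{theorem}

The proof combines a martingale of barycenters, as used in \cite{MN,EMN}, with Enflo's argument \cite{En} for bounding the diagonals of a cube by its edges.

Let $\ell_q(\ell_p)$ be the space of real arrays $z=(z_{jk})_{j,k\geq1}$ with finite norm
\[
\|z\|_{q,p}=\Big(\sum_j\Big(\sum_k|z_{jk}|^p\Big)^{q/p}\Big)^{1/q},
\]
and let $\ell_q^n(\ell_p^n)$ be the subspace of $n\times n$ arrays.

\begin{corollary}\label{mixed-cor}
For $1\leq p,q<\infty$, the following conditions are equivalent.
\begin{enumerate}
\item[$(\mathrm a)$] $\ell_q(\ell_p)$ embeds coarsely into a $\CAT$ space.
\item[$(\mathrm b)$] $\ell_q(\ell_p)$ embeds coarsely into the predual of a von Neumann algebra.
\item[$(\mathrm c)$] $q\leq p\leq2$.
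\end{enumerate}
The same equivalences hold for uniform embeddings.
\end{corollary}

The range $p<q\leq2$ cannot be reached through metric cotype. For example, when $1<p<2$, the space $\ell_2(\ell_p)$ is $2$-uniformly convex \cite{BCL}. It is therefore $2$-barycentric and has sharp metric cotype $2$ (see \cite{EMN}). These are the properties of $\CAT$ spaces on which the proof in \cite{EMN} rests, and yet $\ell_2(\ell_p)$ embeds coarsely into no $\CAT$ space.

We also obtain sharp distortion bounds. Let $Q^n_{q,p}$ be the set $\{0,1\}^{n\times n}$ with the metric induced by $\ell_q^n(\ell_p^n)$. In particular, $Q^n_{2,1}$ is the Pythagorean power of the Hamming cube mentioned above.

\begin{corollary}\label{distortion-cor}
Let $1\leq p\leq2$ and $p\leq q<\infty$, and let $n$ be even. Every embedding of $Q^n_{q,p}$ into a noncommutative $L_p$-space has distortion at least $\frac1{12}n^{1/p-1/q}$. There is an embedding into $S_p$ with distortion at most $n^{1/p-1/q}$.
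\end{corollary}

\subsection{Some questions}
We do not claim that our constants are optimal. Since $S_1$ contains $\ell_1$, its KS constant is at least $2e^2/(e^2-1)$.

\begin{question}
What is the best constant in \eqref{KS-ineq} for $S_1$?
\end{question}

Theorem \ref{embedding-th} suggests a candidate for the nonpositively curved counterpart of the theorems of \cite{AMM,Ra}.

\begin{question}
Suppose that a Banach space embeds coarsely into a $\CAT$ space. Is it linearly isomorphic to a subspace of a noncommutative $L_r$-space for some $0<r\leq1$?
\end{question}

The spaces $Q^n_{q,p}$ do not have uniformly bounded geometry at the scale at which we use them. Our results therefore do not answer the question in \cite{EMN} of whether some space of bounded geometry embeds coarsely into no $\CAT$ space.

\subsection{Organization of the paper}
Section \ref{prelim-sec} collects the facts that we need about $\CAT$ spaces and von Neumann algebras. Section \ref{embedding-sec} contains the proof of Theorem \ref{embedding-th}, and Section \ref{quadratic-sec} that of Theorem \ref{quadratic-th}. These two sections are independent of each other. In Section \ref{KS-sec} we combine them to obtain Theorem \ref{main-th} and Corollary \ref{distortion-cor}. Coarse and uniform embeddings are treated in Section \ref{coarse-sec}.

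\section{Preliminaries}\label{prelim-sec}

The material in this section is known. We include the proofs that are short.

Let $\varphi:Z\to X$ be a map between metric spaces. It has \emph{distortion at most $D$} if there is $s>0$ such that
\[
s\,d_Z(u,v)\leq d_X(\varphi(u),\varphi(v))\leq Ds\,d_Z(u,v)
\]
for all $u,v\in Z$. It is a \emph{coarse embedding} if there are nondecreasing functions $\omega,\Omega:[0,\infty)\to[0,\infty)$ with $\lim_{t\to\infty}\omega(t)=\infty$ such that
\[
\omega(d_Z(u,v))\leq d_X(\varphi(u),\varphi(v))\leq\Omega(d_Z(u,v))
\]
for all $u,v\in Z$. It is a \emph{uniform embedding} if it is injective and both $\varphi$ and $\varphi^{-1}:\varphi(Z)\to Z$ are uniformly continuous.

We use the following form of the definition of nonpositive curvature. See \cite{BH,St} for equivalent forms.

\begin{definition}\label{CAT-def}
A metric space $(X,d)$ is a \emph{$\CAT$ space} if any $x,y\in X$ are joined by a constant speed geodesic $\gamma:[0,1]\to X$ such that
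\begin{equation}\label{CAT-ineq}
d(z,\gamma(t))^2\leq(1-t)d(z,x)^2+t\,d(z,y)^2-t(1-t)d(x,y)^2
\end{equation}
for all $z\in X$ and $t\in[0,1]$.
\end{definition}

This class is closed under rescaling, completion, and finite Pythagorean products, that is, products in which squared distances add.

\begin{lemma}\label{basic-lemma}
Let $(X,d)$ be a complete $\CAT$ space.
\begin{enumerate}
\item[$(1)$] All $x,y,z,w\in X$ satisfy
\[
d(x,z)^2+d(y,w)^2\leq d(x,y)^2+d(y,z)^2+d(z,w)^2+d(w,x)^2.
\]
\item[$(2)$] For any $x_1,\ldots,x_m\in X$, there is a point $b\in X$, called their \emph{barycenter}, such that every $z\in X$ satisfies
\[
d(z,b)^2+\frac1m\sum_{k=1}^m d(b,x_k)^2\leq\frac1m\sum_{k=1}^m d(z,x_k)^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $c$ be the midpoint of $x$ and $z$. Bound $d(y,c)^2$ and $d(w,c)^2$ by \eqref{CAT-ineq}, and use $d(y,w)^2\leq2d(y,c)^2+2d(w,c)^2$.

For (2), put $V(z)=\frac1m\sum_k d(z,x_k)^2$. By \eqref{CAT-ineq} with $t=1/2$, every minimizing sequence for $V$ is Cauchy. Let $b$ be its limit. Applying \eqref{CAT-ineq} to the geodesic $\gamma$ from $b$ to $z$, we get
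\[
V(b)\leq V(\gamma(t))\leq(1-t)V(b)+tV(z)-t(1-t)d(b,z)^2.
\]
Subtract $V(b)$, divide by $t$, and let $t\to0$.
\end{proof}

We call a function $K:S\times S\to[0,\infty)$ on a nonempty set $S$ a \emph{$\CAT$ kernel} if there are a $\CAT$ space $(X,d)$ and a map $F:S\to X$ with $K(u,v)=d(F(u),F(v))^2$ for all $u,v\in S$. These kernels form a closed convex cone, a fact that underlies the duality in \cite{ANN}. We need it in the following form.

\begin{lemma}\label{cone-lemma}
Let $S$ be a nonempty set.
\begin{enumerate}
\item[$(1)$] A finite linear combination of $\CAT$ kernels on $S$ with nonnegative coefficients is a $\CAT$ kernel.
\item[$(2)$] Let $K:S\times S\to[0,\infty)$. Suppose that for every nonempty finite $T\subseteq S$ and every $\varepsilon>0$, some $\CAT$ kernel on $T$ differs from $K$ by at most $\varepsilon$ on $T\times T$. Then $K$ is a $\CAT$ kernel.
\end{enumerate}
\end{lemma}

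\begin{proof}
Part (1) follows by rescaling and taking Pythagorean products.

For (2), fix $s_0\in S$. Let $I$ be the set of pairs $i=(T,\varepsilon)$ as in the statement with $s_0\in T$, directed by increasing $T$ and decreasing $\varepsilon$. For each $i$, choose a $\CAT$ space $(X_i,d_i)$ and a map $F_i:T\to X_i$ that realize the approximating kernel. Put $F_i(s)=F_i(s_0)$ for $s\notin T$. Choose an ultrafilter $\mathcal U$ on $I$ that contains all the sets $\{i:i\geq i_0\}$.

Consider the families $(x_i)\in\prod_iX_i$ with $\lim_{\mathcal U}d_i(x_i,F_i(s_0))<\infty$. Define the distance between two such families to be $\lim_{\mathcal U}d_i(x_i,y_i)$, and identify families at distance zero. Geodesics in the resulting space $X$ can be chosen coordinatewise, and \eqref{CAT-ineq} passes to the limit. Thus $X$ is a $\CAT$ space, and the map $s\mapsto(F_i(s))_i$ realizes $K$.
\end{proof}

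By a \emph{tracial algebra} $(\N,\tau)$ we mean a von Neumann algebra with a faithful normal finite trace, which need not be normalized. For $1\leq p<\infty$, the space $L_p(\N,\tau)$ is the completion of $\N$ in the norm $\|x\|_p=\tau(|x|^p)^{1/p}$, where $|x|=(x^*x)^{1/2}$. For the embedding of the Schatten classes, it suffices to take for $\N$ a matrix algebra with its usual trace.

Let $\mathcal P(\N)$ be the set of positive invertible elements of $\N$. The next proposition is classical for matrices (see \cite[Chapter 6]{Bh} or \cite[Chapter II.10]{BH}). For finite von Neumann algebras, see Andruchow and Larotonda \cite{AL}.

\begin{proposition}\label{positive-cone-prop}
Let $(\N,\tau)$ be a tracial algebra. There is a metric $\delta$ on $\mathcal P(\N)$ with the following properties.
\begin{enumerate}
\item[$(1)$] For every invertible $g\in\N$, the map $a\mapsto gag^*$ is an isometry.
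\item[$(2)$] $\delta(1,a)=\|\log a\|_2$ for every $a\in\mathcal P(\N)$.
\item[$(3)$] $(\mathcal P(\N),\delta)$ is a $\CAT$ space.
\end{enumerate}
\end{proposition}

\begin{proof}
For a curve $\gamma$ in $\mathcal P(\N)$ that is piecewise $C^1$ in the operator norm, define its length to be
\[
\int\|\gamma^{-1/2}\gamma'\gamma^{-1/2}\|_2\,dt
=\int\tau(\gamma^{-1}\gamma'\gamma^{-1}\gamma')^{1/2}\,dt.
\]
Let $\delta(a,b)$ be the infimum of the lengths of such curves from $a$ to $b$. The second expression for the length gives (1).

Write $\gamma=e^H$ with $H=H(t)$ self-adjoint. The operator $Tv=Hv-vH$ is bounded and self-adjoint on $L_2(\N,\tau)$. Differentiating the exponential gives
\[
\gamma^{-1/2}\gamma'\gamma^{-1/2}
=\int_{-1/2}^{1/2}e^{sH}H'e^{-sH}\,ds
=\frac{\sinh(T/2)}{T/2}H'.
\]
Since $\sinh(s)/s\geq1$ on the real line, the right-hand side has $L_2$-norm at least $\|H'\|_2$. Therefore
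\begin{equation}\label{exp-ineq}
\delta(e^H,e^K)\geq\|H-K\|_2
\end{equation}
for all self-adjoint $H,K\in\N$. When $H$ and $K$ commute, the curve $e^{(1-t)H+tK}$ shows that equality holds. Hence $\delta$ is a metric and (2) holds.

To prove (3), let $a,b\in\mathcal P(\N)$, and put $H=\log(a^{-1/2}ba^{-1/2})$. By what we have shown, $\gamma(s)=a^{1/2}e^{sH}a^{1/2}$ is a constant speed geodesic from $a$ to $b$ of length $\|H\|_2$. Fix $t\in[0,1]$. The isometry in (1) with $g=e^{-tH/2}a^{-1/2}$ sends $\gamma(s)$ to $e^{(s-t)H}$. Given $z\in\mathcal P(\N)$, write $gzg^*=e^K$. By \eqref{exp-ineq},
\begin{align*}
(1-t)\delta(z,a)^2+t\,\delta(z,b)^2
&\geq(1-t)\|K+tH\|_2^2+t\|K-(1-t)H\|_2^2\\
&=\|K\|_2^2+t(1-t)\|H\|_2^2\\
&=\delta(z,\gamma(t))^2+t(1-t)\delta(a,b)^2.
\end{align*}
This is \eqref{CAT-ineq}.
\end{proof}

To pass to arbitrary von Neumann algebras, we use Haagerup's reduction theorem.

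\begin{theorem}[Haagerup, Junge and Xu \cite{HJX}]\label{reduction-th}
Let $\M$ be a $\sigma$-finite von Neumann algebra, and let $1\leq p<\infty$. Then $L_p(\M)$ is isometric to a subspace of a Banach space $E$ that contains an increasing sequence of subspaces with dense union, each of which is isometric to $L_p(\N,\tau)$ for some tracial algebra $(\N,\tau)$.
\end{theorem}

\section{Noncommutative $L_p$-spaces in a $\CAT$ space}\label{embedding-sec}

This section is devoted to Theorem \ref{embedding-th}. We let the additive group of a tracial algebra act by unipotent matrices on a space of positive operators, and compute the metric on an orbit. As in Schoenberg's argument, an integral over dilations then produces a homogeneous kernel.

Fix a tracial algebra $(\N,\tau)$. The algebra $M_2(\N)$ of $2\times2$ matrices over $\N$ is tracial, with the trace $\tau_2(a)=\tau(a_{11})+\tau(a_{22})$. Let $\delta$ be the metric on $\mathcal P(M_2(\N))$ given by Proposition \ref{positive-cone-prop}. For $x\in\N$ and $s\geq0$, define
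\[
g_x=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad
P(x)=g_xg_x^*,\qquad
\Phi(s)=8\arsinh^2(s/2).
\]

\begin{lemma}\label{orbit-lemma}
For all $x,y\in\N$, we have
\[
\delta\big(P(x),P(y)\big)^2=\tau\big(\Phi(|x-y|)\big).
\]
\end{lemma}

\begin{proof}
Put $z=x-y$. Because $g_ag_b=g_{a+b}$ for all $a,b\in\N$, the isometry $c\mapsto g_{-y}cg_{-y}^*$ sends $P(y)$ to $1$ and $P(x)$ to $P(z)$. Hence
\[
\delta\big(P(x),P(y)\big)^2=\tau_2\big((\log P(z))^2\big).
\]
Since $\N$ is finite, we can write $z=u|z|$ with $u\in\N$ unitary. The unitary $w=\mathrm{diag}(u,1)$ satisfies $wg_{|z|}w^*=g_z$, so $P(z)=wP(|z|)w^*$. We may therefore replace $z$ by $|z|$ in the last display.

The entries of $P(|z|)$ lie in the commutative algebra generated by $|z|$. Let $\nu$ be the spectral distribution of $|z|$, defined by $\nu(B)=\tau(1_B(|z|))$. Then
\[
\tau_2\big((\log P(|z|))^2\big)=\int\mathrm{Tr}\big((\log A_s)^2\big)\,d\nu(s),
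\qquad
A_s=\begin{pmatrix}1+s^2&s\\s&1\end{pmatrix}.
\]
The positive matrix $A_s$ has determinant $1$ and trace $2+s^2$. Its eigenvalues are thus $e^{\lambda}$ and $e^{-\lambda}$, where $\lambda\geq0$ satisfies $2\cosh\lambda=2+s^2$. This gives $\lambda=2\arsinh(s/2)$, and so $\mathrm{Tr}((\log A_s)^2)=2\lambda^2=\Phi(s)$.
\end{proof}

\begin{proposition}\label{tracial-prop}
For $0<p<2$, the function $(x,y)\mapsto\tau(|x-y|^p)$ is a $\CAT$ kernel on $\N$.
\end{proposition}

\begin{proof}
We have $\Phi(t)\sim2t^2$ as $t\to0$, and $\Phi(t)\sim8(\log t)^2$ as $t\to\infty$. Hence
\[
c_p=\int_0^\infty\Phi(t)\,\frac{dt}{t^{1+p}}
\]
is finite and positive. A change of variables shows that
\[
\int_0^\infty\Phi(ts)\,\frac{dt}{t^{1+p}}=c_ps^p\qquad(s\geq0).
\]
Integrate this identity against the spectral distribution of $|x-y|$. By Tonelli's theorem and Lemma \ref{orbit-lemma},
\begin{equation}\label{integral-eq}
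\tau(|x-y|^p)=\frac1{c_p}\int_0^\infty\delta\big(P(tx),P(ty)\big)^2\,\frac{dt}{t^{1+p}}.
\end{equation}

For each $t>0$, the function $\delta(P(tx),P(ty))^2$ of $(x,y)$ is a $\CAT$ kernel by Proposition \ref{positive-cone-prop}. For fixed $x$ and $y$, it is continuous in $t$ by Lemma \ref{orbit-lemma}. On any finite subset of $\N$, the right-hand side of \eqref{integral-eq} is therefore a limit of finite Riemann sums with nonnegative coefficients. Lemma \ref{cone-lemma} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embedding-th}]
The space $L_2(\M)$ is a Hilbert space, so assume $1\leq p<2$. Since the completion of a $\CAT$ space is $\CAT$, it is enough to show that $\|x-y\|_p^p$ is a $\CAT$ kernel on $L_p(\M)$. Let $T\subseteq L_p(\M)$ be finite. By Lemma \ref{cone-lemma}(2) and Proposition \ref{tracial-prop}, it suffices to approximate the distances in $T$ arbitrarily well by the $L_p$-distances between elements of a tracial algebra.

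If $L_p(\M)=S_p$, compress the elements of $T$ to the span of the first $N$ basis vectors. These compressions are $N\times N$ matrices, and they converge in $S_p$ to the given elements as $N\to\infty$.

In general, the left and right supports of an element of $L_p(\M)$ are $\sigma$-finite projections. Let $e$ be the supremum of the supports of the elements of $T$. Then $e\M e$ is $\sigma$-finite, and $T$ lies in $eL_p(\M)e$, which is isometric to $L_p(e\M e)$. By Theorem \ref{reduction-th}, all the points of $T$ can be approximated arbitrarily well by points of a single space $L_p(\N,\tau)$. Since $\N$ is dense in $L_p(\N,\tau)$, the required approximation follows.
\end{proof}

\begin{remark}
The power $p/2$ of the norm in Theorem \ref{embedding-th} cannot be increased for $S_p$. Indeed, $S_p$ contains a quadrilateral with sides $1$ and diagonals $2^{1/p}$. If the metric $\|x-y\|_p^\theta$ embeds isometrically into a $\CAT$ space, then Lemma \ref{basic-lemma}(1) gives $2\cdot2^{2\theta/p}\leq4$, that is, $\theta\leq p/2$.
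\end{remark}

\section{Commuting involutions of a $\CAT$ space}\label{quadratic-sec}

We derive Theorem \ref{quadratic-th} from a statement about isometric actions of $\F_2^{n\times m}$. The image of a point $y$ under a group element $a$ is written $a\cdot y$. Since the group is abelian,
\begin{equation}\label{commute-eq}
d\big(b\cdot y,a\cdot(b\cdot y)\big)=d(y,a\cdot y)
\end{equation}
for all group elements $a$ and $b$. The first lemma is Enflo's argument \cite{En} in this setting.

\begin{lemma}\label{Enflo-lemma}
Let $\F_2^{n\times m}$ act by isometries on a complete $\CAT$ space $(Y,d)$. For all $c\in Y$ and $h_1,\ldots,h_l\in\F_2^{n\times m}$,
\[
d\big(c,(h_1+\cdots+h_l)\cdot c\big)^2\leq\sum_{i=1}^l d(c,h_i\cdot c)^2.
\]
\end{lemma}

\begin{proof}
By induction, we may assume $l=2$. Consider the quadrilateral with consecutive vertices
\[
c,\qquad h_1\cdot c,\qquad(h_1+h_2)\cdot c,\qquad h_2\cdot c.
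\]
By \eqref{commute-eq}, two of its sides have length $d(c,h_1\cdot c)$, and the other two have length $d(c,h_2\cdot c)$. Since $h_2-h_1=h_1+h_2$, both diagonals have length $d(c,(h_1+h_2)\cdot c)$. Now apply Lemma \ref{basic-lemma}(1).
\end{proof}

Applied directly to a given point $y$, this lemma would lose a factor of order $m$. We apply it instead to an auxiliary point $c_j$, which the entries of the $j$th row move to nearly the same place, and whose orbit passes close to $y$.

\begin{proposition}\label{action-prop}
Let $m$ be even, and let $\F_2^{n\times m}$ act by isometries on a complete $\CAT$ space $(Y,d)$. Every $y\in Y$ satisfies
\[
\sum_{j=1}^n d(y,r_j\cdot y)^2\leq\big(2\sqrt n+\sqrt{2m}\big)^2\,\E\, d(y,t_\kappa\cdot y)^2.
\]
\end{proposition}

\begin{proof}
Put $D=\E\, d(y,t_\kappa\cdot y)^2$. Define points $c_n,c_{n-1},\ldots,c_0$ by downward induction: let $c_n=y$, and let $c_{j-1}$ be the barycenter of $e_{j1}\cdot c_j,\ldots,e_{jm}\cdot c_j$. These points do not depend on $\kappa$. Set
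\[
a_j=\frac1m\sum_{k=1}^m d(c_{j-1},e_{jk}\cdot c_j)^2\qquad(1\leq j\leq n),
\]
and
\[
s_j=\sum_{i=1}^j e_{i\kappa_i},\qquad u_j=\E\, d(y,s_j\cdot c_j)^2\qquad(0\leq j\leq n).
\]
Then $u_0\geq0$ and $u_n=D$.

We first bound $a_j$ and $u_j$. Fix $\kappa_1,\ldots,\kappa_{j-1}$, and put $z=s_{j-1}\cdot y$. Since $s_{j-1}$ acts as an isometric involution, Lemma \ref{basic-lemma}(2) gives
\begin{align*}
\frac1m\sum_{k=1}^m d\big(y,(s_{j-1}+e_{jk})\cdot c_j\big)^2
&=\frac1m\sum_{k=1}^m d(z,e_{jk}\cdot c_j)^2\\
&\geq d(z,c_{j-1})^2+a_j\\
&=d(y,s_{j-1}\cdot c_{j-1})^2+a_j.
\end{align*}
Averaging over $\kappa_1,\ldots,\kappa_{j-1}$, we obtain $u_j\geq u_{j-1}+a_j$. Consequently,
\begin{equation}\label{martingale-ineq}
\sum_{j=1}^n a_j\leq D,\qquad\max_{0\leq j\leq n}u_j\leq D.
\end{equation}

Next we estimate the displacement of $c_j$ under $r_j$. Because $m$ is even, $r_j$ is the sum of the $m/2$ elements $e_{j,2l-1}+e_{j,2l}$. By Lemma \ref{Enflo-lemma} and the triangle inequality through $c_{j-1}$,
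\begin{align}
d(c_j,r_j\cdot c_j)^2
&\leq\sum_{l=1}^{m/2}d(e_{j,2l-1}\cdot c_j,\,e_{j,2l}\cdot c_j)^2\label{row-ineq}\\
&\leq2\sum_{k=1}^m d(c_{j-1},e_{jk}\cdot c_j)^2=2ma_j.\notag
\end{align}

Finally we return to $y$. For every $\kappa$, apply the triangle inequality along the points $y$, $s_j\cdot c_j$, $r_j\cdot(s_j\cdot c_j)$ and $r_j\cdot y$. By \eqref{commute-eq}, this yields
\[
d(y,r_j\cdot y)\leq2d(y,s_j\cdot c_j)+d(c_j,r_j\cdot c_j).
\]
The expectation of $d(y,s_j\cdot c_j)$ is at most $\sqrt{u_j}$. Hence \eqref{martingale-ineq} and \eqref{row-ineq} give
\[
d(y,r_j\cdot y)\leq2\sqrt D+\sqrt{2ma_j}.
\]
Using the triangle inequality in $\ell_2^n$ and \eqref{martingale-ineq} once more, we conclude that
\[
\Big(\sum_{j=1}^n d(y,r_j\cdot y)^2\Big)^{1/2}
\leq2\sqrt{nD}+\Big(2m\sum_{j=1}^n a_j\Big)^{1/2}
\leq\big(2\sqrt n+\sqrt{2m}\big)\sqrt D.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{quadratic-th}]
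We may replace $X$ by its completion. Let $Y$ be the set of all maps $\F_2^{n\times m}\to X$, with the metric
\[
d(h,h')=\big(\E\, d_X(h(x),h'(x))^2\big)^{1/2}.
\]
This is a rescaled finite Pythagorean power of $X$, so it is a complete $\CAT$ space. The group $\F_2^{n\times m}$ acts on $Y$ isometrically by $(a\cdot h)(x)=h(x+a)$. Proposition \ref{action-prop} with $y=f$ is exactly \eqref{quadratic-ineq}.
\end{proof}

\section{The Kwapie\'n--Sch\"utt inequality in noncommutative $L_p$-spaces}\label{KS-sec}

The results of the last two sections combine as follows.

\begin{proposition}\label{Lp-KS-prop}
Let $1\leq p\leq2$, let $\M$ be a von Neumann algebra, and let $n$ be even. Every map $f:\F_2^{n\times n}\to L_p(\M)$ satisfies
\[
\frac1n\sum_{j=1}^n\E\,\|f(x+r_j)-f(x)\|_p^p
\leq(6+4\sqrt2)\,\E\,\|f(x+t_\kappa)-f(x)\|_p^p.
\]
\end{proposition}

\begin{proof}
Let $F$ be the map in Theorem \ref{embedding-th}. Apply Theorem \ref{quadratic-th} to $F\circ f$ with $m=n$, and note that $(2\sqrt n+\sqrt{2n})^2=(6+4\sqrt2)n$.
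\end{proof}

\begin{proof}[Proof of Theorem \ref{main-th}]
This is the case $p=1$ of Proposition \ref{Lp-KS-prop}.
\end{proof}

For $x\in\F_2^{n\times n}$, let $\bar x$ be the real matrix with the same entries in $\{0,1\}$. For all $x$, $j$ and $\kappa$, we have
\begin{equation}\label{steps-eq}
\|\overline{x+r_j}-\bar x\|_{q,p}=n^{1/p},\qquad
\|\overline{x+t_\kappa}-\bar x\|_{q,p}=n^{1/q}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{distortion-cor}]
Let $\varphi:Q^n_{q,p}\to L_p(\M)$ have distortion at most $D$. Apply Proposition \ref{Lp-KS-prop} to $f(x)=\varphi(\bar x)$. By \eqref{steps-eq},
\[
n\leq(6+4\sqrt2)D^pn^{p/q}.
\]
Since $(6+4\sqrt2)^{1/p}<12$, the lower bound follows. For the upper bound, H\"older's inequality gives
\[
\|z\|_{q,p}\leq\|z\|_{p,p}\leq n^{1/p-1/q}\|z\|_{q,p}
\]
for all $n\times n$ arrays $z$, and $\ell_p^n(\ell_p^n)$ is isometric to a space of diagonal matrices in $S_p$.
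\end{proof}

\section{Banach spaces in a $\CAT$ space}\label{coarse-sec}

It remains to prove Corollaries \ref{Schatten-cor} and \ref{mixed-cor}. All Banach spaces in this section are regarded as real spaces. The next proposition uses the rescaling argument by which the inequality of \cite{NS} rules out coarse and uniform embeddings.

\begin{proposition}\label{obstruction-prop}
Let $1\leq p<q<\infty$, and let $E$ be a Banach space. Suppose that there are $C<\infty$ and linear maps $T_n:\ell_q^n(\ell_p^n)\to E$ such that
\[
\|z\|_{q,p}\leq\|T_nz\|\leq C\|z\|_{q,p}
\]
for all $n$ and $z$. Then $E$ has no coarse or uniform embedding into a $\CAT$ space, and $E$ is not a KS space. These conclusions hold in particular when $E$ contains an isometric copy of $\ell_q$ for some $2<q<\infty$.
\end{proposition}

\begin{proof}
Let $\varphi$ be a map from $E$ to a $\CAT$ space $(X,d)$. For $\lambda>0$ and even $n$, apply Theorem \ref{quadratic-th} to $f(x)=\varphi(\lambda T_n\bar x)$ with $m=n$. By \eqref{steps-eq},
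\begin{equation}\label{moduli-ineq}
\inf_{\|u-v\|\geq\lambda n^{1/p}}d(\varphi(u),\varphi(v))
\leq(2+\sqrt2)\sup_{\|u-v\|\leq C\lambda n^{1/q}}d(\varphi(u),\varphi(v)).
\end{equation}
Suppose that $\varphi$ is a coarse embedding, and take $\lambda=n^{-1/q}$. As $n\to\infty$, the left-hand side of \eqref{moduli-ineq} tends to infinity, while the right-hand side is a finite constant. Suppose instead that $\varphi$ is a uniform embedding, and take $\lambda=n^{-1/p}$. Then the left-hand side is a positive constant, while the right-hand side tends to zero. Both cases are impossible.

If $E$ were a KS space with constant $K$, then \eqref{KS-ineq} for $f(x)=T_n\bar x$ would give $n^{1/p}\leq KCn^{1/q}$ for all even $n$. This is false.

For the last assertion, Khintchine's inequality provides linear embeddings of $\ell_2^n$ into $\ell_q^{2^n}$ whose distortion is bounded in terms of $q$ alone. Applying them to each row embeds $\ell_q^n(\ell_2^n)$ into $\ell_q$ with the same bound. Thus the hypothesis holds with $p=2$.
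\end{proof}

\begin{proof}[Proof of Corollary \ref{mixed-cor}]
The following argument applies to both kinds of embedding. Recall that $L_p$ is linearly isometric to a subspace of $L_q$ whenever $1\leq q\leq p\leq2$ (see \cite{BL}). If (c) holds, then $\ell_q(\ell_p)$ therefore embeds isometrically into $\ell_q(L_q)$, which is isometric to $L_q$, and hence into $L_1$. This proves (b).

The map in Theorem \ref{embedding-th} is both a coarse and a uniform embedding, so (b) implies (a).

If (c) fails, then $p<q$ or $p>2$. In the second case, $\ell_q(\ell_p)$ contains $\ell_p$ with $p>2$. In either case, Proposition \ref{obstruction-prop} shows that (a) fails.
\end{proof}

The following fact is known. We supply a proof for the reader's convenience.

\begin{proposition}\label{not-Hilbert-prop}
For $1\leq p<2$, the space $S_p$ has no coarse or uniform embedding into a Hilbert space.
\end{proposition}

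\begin{proof}
Suppose otherwise. By the theorems of \cite{AMM,Ra} quoted in Section \ref{intro-sec}, $S_p$ is isomorphic to a subspace of an $L_0$-space over a probability space. By Nikishin's factorization theorem, every Banach space with this property is isomorphic to a subspace of $L_{1/2}(\mu)$ for some probability measure $\mu$ (see \cite[Chapter 8]{BL}). Let $T:S_p\to L_{1/2}(\mu)$ be such an isomorphic embedding. On real $n\times n$ matrices, it has the form $(Tz)(\omega)=\langle\xi(\omega),z\rangle$ for a measurable matrix-valued function $\xi$.

Let $u$ and $v$ be independent standard Gaussian vectors in $\mathbb R^n$, let $G$ be an $n\times n$ matrix with independent standard Gaussian entries, and put $\beta=\E|v_1|^{1/2}$. If a fixed matrix $\xi$ has singular values $\sigma_1,\ldots,\sigma_n$, then rotation invariance and the concavity of $t\mapsto t^{1/4}$ give
\[
\E|\langle\xi,uv^{\mathsf T}\rangle|^{1/2}
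=\beta\,\E\Big(\sum_i\sigma_i^2v_i^2\Big)^{1/4}
\geq\beta^2\|\xi\|_2^{1/2}
=\beta\,\E|\langle\xi,G\rangle|^{1/2}.
\]
Substitute $\xi=\xi(\omega)$ and integrate with respect to $\mu$. We obtain
\[
\E\|G\|_p^{1/2}\leq C\,\E\|uv^{\mathsf T}\|_p^{1/2}\leq Cn^{1/2},
\]
with $C$ independent of $n$.

On the other hand, with probability tending to $1$, we have $\|G\|_2^2\geq n^2/2$ and $\|G\|_{\mathrm{op}}\leq3\sqrt n$. Since $\|G\|_2^2\leq\|G\|_p^p\|G\|_{\mathrm{op}}^{2-p}$, on this event $\|G\|_p\geq cn^{1/p+1/2}$ for a constant $c>0$. Because $1/p+1/2>1$, this contradicts the previous estimate for large $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Schatten-cor}]
Assume $p\leq2$. Then (a) and (b) follow from Theorem \ref{embedding-th}. Moreover, $S_p$ is isometric to a subspace of the predual of a von Neumann algebra. This is trivial for $p=1$, classical for $p=2$, and a theorem of Junge \cite{Ju} for $1<p<2$. Hence (c) follows from Theorem \ref{main-th}.

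If $p>2$, the diagonal operators form an isometric copy of $\ell_p$ in $S_p$, so (a), (b) and (c) all fail by Proposition \ref{obstruction-prop}. The final assertion now follows from Proposition \ref{not-Hilbert-prop}.
\end{proof}

\end{document}
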